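# The Kühnel and Grünbaum–Kalai–Sarkaria conjectures without tameness assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the number of $k$-faces of a complex that embeds topologically, or merely modulo 2, in an arbitrary topological $2k$-manifold. This proves Kühnel's generalized Heawood inequality and the sharp Grünbaum–Kalai–Sarkaria inequality in that generality. We also prove the balanced analogue conjectured by Kalai, Nevo and Novik, and the Kalai–Sarkaria conjecture for symmetric shifting. As a corollary we determine the $\mathbb Z_2$-genus of complete and complete bipartite graphs.

## 1. Introduction

Complexes are finite and simplicial, with vertex set $[n]$, and $f_i$ is the number of $i$-dimensional faces. Throughout, $k\ge1$. Manifolds are topological and need not be compact, orientable or triangulable. Put $\beta_k(M)=\dim H_k(M;\mathbb F_2)$.

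A continuous map $f:K\to M$ is an *almost embedding* if disjoint faces have disjoint images. If $\dim K\le k$ and $\dim M=2k$, then $f$ is a *$\mathbb Z_2$-embedding* if

- disjoint faces whose dimensions sum to less than $2k$ have disjoint images, and
- disjoint $k$-faces have intersection number $0$ modulo 2 (see §2).

In these dimensions, embeddings are almost embeddings, and almost embeddings are $\mathbb Z_2$-embeddings.

### The problems and previous results

**Kühnel's conjecture** [Kü] says that if the complete $k$-complex on $n\ge 2k+2$ vertices embeds in a $(k-1)$-connected $2k$-manifold $M$, then
$$\binom{n-k-2}{k+1}\le\binom{2k+1}{k}\beta_k(M).\tag{1}$$
The **Grünbaum–Kalai–Sarkaria conjecture** says that $f_k\le(k+2)f_{k-1}$ for every $k$-complex that embeds in $S^{2k}$. It follows from the **Kalai–Sarkaria conjecture** [Ka, Conjecture 27] on algebraic shifting, recalled in §6.

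Adiprasito [A] derived both inequalities from his hard Lefschetz theorem, for subcomplexes of triangulated manifolds. Adiprasito and Patáková [AP] reduce PL embeddings to that case. PL approximation then covers topological embeddings in PL manifolds when $k\ge3$. (See [DS] for reservations about this route.) For $S^4$, the join construction in [HNS] reduces $k=2$ to $k=3$, but loses the sharp constant.

These methods do not apply to $\mathbb Z_2$-embeddings. For those, with $M$ a compact PL manifold, the best bound toward (1) is
$$\beta_k(M)\gtrsim \frac{n^2}{2^k(k+1)^2},$$
due to Dzhenzher and Skopenkov [DS]. It followed linear bounds in [G+, PT]. For the join $[n]^{*(k+1)}$, the bound in [DS] is $(n-3)^2/2^k$.

The *$\mathbb Z_2$-genus* $g_0(G)$ of a graph is the least genus of an orientable surface on which $G$ can be drawn with every two nonadjacent edges crossing evenly. Fulek and Kynčl [FK] proved
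$$g_0(K_{m,n})\ge\frac{(m-2)(n-2)}4-\frac{m-3}2\qquad(n\ge m\ge3).$$

### Results

For a map $f:K\to M$, let $b$ be the rank of the mod 2 intersection form on $f_*H_k(K;\mathbb F_2)$. Thus $b\le\beta_k(M)$.

**Theorem 1.** *If $f$ is a $\mathbb Z_2$-embedding of a $k$-complex $K$ in a $2k$-manifold, then*
$$f_k\le(k+2)f_{k-1}+\binom{2k+1}{k}b,$$
*and, if $n\ge2k+2$,*
$$f_k\le\binom n{k+1}-\binom{n-k-2}{k+1}+\binom{2k+1}{k}b.$$
*In particular, (1) holds for all $\mathbb Z_2$-embeddings in all $2k$-manifolds.*

For $M=S^{2k}$, the second bound is attained by the $k$-skeleton of the cyclic $(2k+1)$-polytope. For example, the maximum number of triangles in a 2-complex with $n\ge6$ vertices that embeds topologically in $\mathbb R^4$ is exactly $2n^2-12n+20$.

A $k$-complex is *balanced* if its vertices are colored with $k+1$ colors so that no edge is monochromatic.

**Theorem 2.** *If in addition $K$ is balanced, then $f_k\le2f_{k-1}+2^kb$. If $K=[n_1]*\dots*[n_{k+1}]$ with all $n_c\ge2$, then $\prod_c(n_c-2)\le2^kb$.*

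The proof also gives the balanced shifting conjecture of Kalai, Nevo and Novik [KNN, Conjecture 8.2].

For $k=1$, these lower bounds match the genus formulas of Ringel and Ringel–Youngs [R]. Since $g_0$ is at most the genus, we get:

**Corollary.** $g_0(K_n)=\lceil(n-3)(n-4)/12\rceil$ *for $n\ge4$, and* $g_0(K_{m,n})=\lceil(m-2)(n-2)/4\rceil$ *for $m,n\ge2$.*

**Theorem 3.** *Let $d\ge2$, and let $K$ be a complex that almost embeds in $S^{d-1}$. Let $A$ be its Stanley–Reisner ring over an infinite field of characteristic $0$ or $2$, modulo $d$ generic linear forms. For a further generic linear form $\ell$, the map*
$$\ell^{d-2j}:A_j\to A_{d-j}$$
*is surjective for $0\le j<d/2$. Consequently the Kalai–Sarkaria conjecture holds for symmetric shifting.*

**What is new.** The PL cases of Theorems 1 and 3 are essentially those of [A, AP], which we do not use. We remove all tameness assumptions, notably for 2-complexes in 4-manifolds, and Theorem 1 also covers $\mathbb Z_2$-embeddings. I know of no earlier proof of Theorem 2 for $k\ge2$, even for PL embeddings. We do not treat the exterior-shifting version of the Kalai–Sarkaria conjecture.

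### Method and credit

Flapan, Howards, Lawrence and Mellor [FHLM] showed that intrinsic linking does not depend on the ambient 3-manifold. Their idea is that once the relevant cycles are null-homologous, a Conway–Gordon parity sum is independent of both the embedding and the manifold. It can therefore be computed in a standard model. They make the cycles null-homologous by lifting to the universal cover.

We follow this plan with a weighted parity sum over vertex links. Instead of lifting, we impose $\binom{2k+1}{k}b$ linear conditions on the weights. The weights are stresses in the sense of Lee [L] and Tay–White–Whiteley [TWW], and we show that the sum is nonzero for every nonzero generic stress.

The idea of proving such anisotropy over a rational function field of characteristic 2, and deducing Lefschetz properties from it, is due to Papadakis and Petrotou [PP]; see also [APP]. A related comparison of the intersection form with the van Kampen obstruction appears in [PT].

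## 2. A parity sum that does not depend on the manifold

Let $F$ be a field of characteristic 2. Let $X$ be a nonnegatively graded chain complex over $F$ with a chain involution $T$. A *Smith cochain of height $m$* is a linear functional $\varphi$ on the chains of degree at most $m$ such that
$$\varphi(\partial c)=\varphi(c+Tc)\qquad(c\in X_j,\ 1\le j\le m).$$

**Lemma 4.** *Suppose $T$ freely permutes a basis of $X_j$ for each $j>0$. Two Smith cochains of height $m$ that agree on $X_0$ agree on all $T$-invariant cycles of degree at most $m$.*

*Proof.* An invariant cycle $z$ of positive degree has the form $c+Tc$. Then $\partial c$ is an invariant cycle of lower degree. Each Smith cochain takes the same value on $z$ as on $\partial c$. Induct on the degree. ∎

Let $E(K)$ have as basis the ordered pairs $(\alpha,\beta)$ of disjoint, possibly empty, faces of $K$. The degree is $|\alpha|+|\beta|$, the boundary deletes one vertex in all possible ways, and $T$ swaps the entries.

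List the elements of $\alpha\cup\beta$ in increasing order. Put $\operatorname{alt}(\alpha,\beta)=1$ if they belong alternately to $\alpha,\beta,\alpha,\dots$, starting with $\alpha$, and put $\operatorname{alt}(\alpha,\beta)=0$ otherwise. In particular, $\operatorname{alt}(\emptyset,\emptyset)=1$. The next observation goes back to Ky Fan.

**Lemma 5.** *The functional $\operatorname{alt}$ is a Smith cochain of every height.*

*Proof.* Encode a pair as a nonempty word in the letters $\alpha,\beta$. We count the letters whose deletion leaves $\alpha\beta\alpha\cdots$. If the word alternates, there is exactly one: the last letter if the word starts with $\alpha$, and the first otherwise. If it does not alternate, it has two equal adjacent letters. One of these must be deleted, and both deletions give the same word, so the count is even. ∎

### Intersection numbers

Let $M$ be a $2k$-manifold. By attaching an open collar, we may assume it has no boundary. Let $\Delta$ be the diagonal of $M\times M$, and let $T$ swap the factors.

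We use the mod 2 Thom isomorphism for topological manifolds [S, §§5.7, 6.2]. It says that $H^j(M\times M,M\times M\setminus\Delta)=0$ for $j<2k$. In degree $2k$, there is a unique class $U$ that restricts to the generator of $H^{2k}(M,M\setminus x)$ on every slice $M\times\{x\}$. For connected $M$ it is the only nonzero class of that degree. Working componentwise, we get $T^*U=U$.

The intersection form is $\Omega(a,a')=\langle U,a\times a'\rangle$. The intersection number of disjoint $k$-faces $\sigma,\tau$ is the value of $U$ on the relative cycle $(f\times f)(\sigma\times\tau)$. For transverse maps, this is the parity of the number of crossings.

Let $Z_k$ be the space of $k$-cycles of $K$ over $F$. Write $\Omega_f:Z_k\otimes Z_k\to F$ for the pullback of $\Omega$. Call $y=\sum y_{\sigma\tau}\,\sigma\otimes\tau\in Z_k\otimes Z_k$ *thin* if $y_{\sigma\tau}=0$ whenever $|\sigma\cap\tau|\ge2$. Define
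$$L(y)=\sum_v\ \sum_{\sigma\cap\tau=\{v\}}y_{\sigma\tau}\operatorname{alt}(\sigma\setminus v,\tau\setminus v).$$

**Proposition 6.** *Let $y$ be thin.*

(a) $L(Ty)=L(y)$.

(b) *Suppose also that $y_{\sigma\tau}=y_{\tau\sigma}$ whenever $\sigma\cap\tau\ne\emptyset$. Then $\Omega_f(y)=L(y)$ for every $\mathbb Z_2$-embedding $f$ of $K$ in any $2k$-manifold $M$.*

*Proof.* Let $C$ be the unaugmented chain complex of $K$. Let $D$ be the quotient of $C\otimes C$ by the subcomplex spanned by pairs of disjoint faces. The pairs meeting in exactly one vertex span a subcomplex $D'\subseteq D$. Deleting the common vertex gives an equivariant isomorphism
$$D'\cong\bigoplus_vE(\operatorname{lk}v).$$
By Lemma 5, $\operatorname{alt}$ defines a Smith cochain on $D'$, with value 1 on each $v\otimes v$. The image $\bar y$ of $y$ is a cycle in $D'$, and $L(y)=\operatorname{alt}(\bar y)$. Hence
$$L(y)+L(Ty)=\operatorname{alt}(\partial\bar y)=0,$$
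which proves (a).

For (b), we construct a second Smith cochain. Let $X$ be the mod 2 singular chain complex of $(M\times M,M\times M\setminus\Delta)$. Choose a cocycle $\varphi_{2k}$ representing $U$. For $j=2k,\dots,1$, choose $\varphi_{j-1}$ with
$$\varphi_{j-1}\partial=\varphi_j(1+T).$$
This is possible for $j=2k$ because $T^*U=U$. For $j<2k$, the right side is a cocycle, since $\varphi_j(1+T)\partial=\varphi_{j+1}(1+T)^2=0$. It is therefore a coboundary. We obtain a Smith cochain $\varphi$ of height $2k$.

We claim that $\varphi(x,x)=1$ for every $x\in M$. Take a chart $\chi:\mathbb R^{2k}\to M$ centered at $x$. Pull $\varphi$ back to $(\mathbb R^{2k},\mathbb R^{2k}\setminus0)$ along $u\mapsto(\chi(u),\chi(-u))$, which is equivariant for the antipodal map. The homotopy of pairs $(\chi(u),\chi(-tu))$, $0\le t\le1$, shows that $U$ pulls back to the generator.

With $u_1,\dots,u_{2k}$ the standard basis, let
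$$h_j=\sum_{\text{signs}}[0,\pm u_1,\dots,\pm u_{j-1},u_j].$$
As relative chains, $\partial h_j=h_{j-1}+Th_{j-1}$ for $j\ge2$, and $\partial h_1=[0]$. The cross-polytope $h_{2k}+Th_{2k}$ generates the relative homology. Therefore
$$1=\varphi(h_{2k}+Th_{2k})=\dots=\varphi(h_1+Th_1)=\varphi([0]),$$
which proves the claim.

Extend scalars to $F$. The Eilenberg–Zilber shuffle map followed by $f\times f$ is an equivariant chain map $g:C\otimes C\to X$. The definition of a $\mathbb Z_2$-embedding implies that $\varphi g$ vanishes on all pairs of disjoint faces. So $\varphi g$ induces a Smith cochain on $D'$, with value 1 on each $v\otimes v$. Since $\bar y$ is an invariant cycle, Lemma 4 gives
$$\Omega_f(y)=\varphi g(\bar y)=\operatorname{alt}(\bar y)=L(y).\qquad∎$$

## 3. Stresses

Let $p_1,\dots,p_n\in F^m$. An *$s$-stress* is an $F$-valued function $\omega$ on the $s$-subsets of $[n]$ such that
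$$\sum_{v\notin\rho}\omega(\rho\cup v)\,p_v\in\operatorname{span}(p_u:u\in\rho)\qquad\text{whenever }|\rho|=s-1.\tag{2}$$
Let $W=\{w\in F^n:\sum_v w_vp_v=0\}$. Each $w\in W$ gives a *product stress* $\hat w(\sigma)=\prod_{v\in\sigma}w_v$.

**Lemma 7.** *Suppose $F$ is infinite, every set of at most $m$ of the $p_v$ is independent, and $s\le m$. Then the product stresses span the space of $s$-stresses. For $n\ge m$ and $s\ge1$, this space has dimension $\binom{n-m+s-1}{s}$.*

*Proof.* For $s=0$, the space is spanned by the empty product. For $s\ge1$ and $n\le m$, it is zero. Otherwise we induct on $n$.

Send $\omega$ to the function $\alpha\mapsto\omega(\alpha\cup n)$. This is an $(s-1)$-stress for the images of $p_1,\dots,p_{n-1}$ in $F^m/Fp_n$. The kernel of this map is the space of $s$-stresses for $p_1,\dots,p_{n-1}$. Both smaller configurations satisfy the hypotheses.

The linear dependencies of the quotient configuration are the restrictions $w'$ of elements $w\in W$. Our map sends $\hat w$ to $w_n\widehat{w'}$. Since $n>m$, the coordinate $w_n$ is not identically zero on $W$.

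Suppose a linear functional $\lambda$ on the target kills every $w_n\widehat{w'}$. Then the polynomial $w_n\lambda(\widehat{w'})$ vanishes on $W$, and hence so does $\lambda(\widehat{w'})$. By induction, $\lambda=0$. Thus the images of the product stresses span the target. The kernel is spanned by product stresses by induction. This proves the spanning statement, and Pascal's rule gives the dimension. ∎

Let $\Lambda=F[e_1,\dots,e_m]/(e_1^2,\dots,e_m^2)$ be the exterior algebra of $F^m$. Write $p_v=\sum_ip_{vi}e_i$ and $p_\sigma=\prod_{v\in\sigma}p_v$. Note that $p_v^2=0$. Let $[\xi]$ denote the coefficient of $e_1\cdots e_m$ in $\xi\in\Lambda$.

The following is a characteristic 2 form of the classical Pfaffian formula for a sum of minors.

**Lemma 8.** *Let $q_1,\dots,q_n\in F^m$ and $J\subseteq[m]$. The coefficient of $e_J$ in $\sum_{|S|=|J|}q_S$ is*
$$\sum_\mu\prod_{B\in\mu}\Big(\sum_v\prod_{i\in B}q_{vi}\Big),$$
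*where $\mu$ runs over the partitions of $J$ into blocks of size one or two.*

*Proof.* The coefficient is the sum of $\prod_{i\in J}q_{g(i),i}$ over injections $g:J\to[n]$. In the displayed expression, an arbitrary map $g$ is counted once for each permutation $\iota$ of $J$ with $\iota^2=1$ and $g\iota=g$. Pairing permutations with their inverses shows that this count has the parity of $\prod_v|g^{-1}(v)|!$. That number is odd exactly when $g$ is injective. ∎

For $w\in F^n$ and $2t\le m$, put
$$P_t(w)=\sum_\mu\ \prod_{\{i,j\}\in\mu}\Big(\sum_vw_v^2\,p_{vi}p_{vj}\Big),$$
where $\mu$ runs over the perfect matchings of $[2t]$.

The *generic configuration* is the one in which the $p_{vi}$ are independent indeterminates and $F=\mathbb F_2(p_{vi})$. The squarefree monomials in the $p_{vi}$ then form a basis of $F$ over its subfield of squares. For $\sigma=\{v_1<\dots<v_t\}$, let $\pi_\sigma$ extract the coefficient of
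$$\prod_{l=1}^tp_{v_l,2l-1}\,p_{v_l,2l}$$
in this basis.

Each term in the expansion of $P_t(w)$ is a square times a monomial that uses each column index in $[2t]$ exactly once. The monomial above arises from exactly one term. Hence
$$\pi_\sigma\big(\lambda^2P_t(w)\big)=\big(\lambda\,\hat w(\sigma)\big)^2\qquad(\lambda\in F).\tag{3}$$

## 4. Proof of Theorem 1

Take $m=2k+2$ and $s=k+1$. For now the vectors $p_v$ are arbitrary.

For a stress $\omega$, condition (2) implies that $\sum_\sigma\omega(\sigma)p_\sigma\,\sigma$ is a cycle of the complete $k$-complex with coefficients in $\Lambda$. For an $s$-set $I\subseteq[m]$, let $a_I(\omega)$ be its $e_I$-component, which is a $k$-cycle over $F$. Define
$$y(\omega,\omega')=\sum_{I\ni1}a_I(\omega)\otimes a_{[m]\setminus I}(\omega').\tag{4}$$

The terms of $p_\sigma$ containing $e_1$ sum to $\sum_{u\in\sigma}p_{u1}e_1p_{\sigma\setminus u}$. So the coefficient of $\sigma\otimes\tau$ in (4) is
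$$\omega(\sigma)\omega'(\tau)\sum_{u\in\sigma}p_{u1}[e_1p_{\sigma\setminus u}p_\tau].$$
This vanishes if $|\sigma\cap\tau|\ge2$. If $\sigma\cap\tau=\{v\}$, it equals
$$\omega(\sigma)\omega'(\tau)\,p_{v1}[e_1p_{\sigma\cup\tau}].\tag{5}$$
Thus $y(\omega,\omega')$ is thin, and $Ty(\omega,\omega')$ agrees with $y(\omega',\omega)$ on intersecting pairs.

By Proposition 6(a), the bilinear form $L(y(\omega,\omega'))$ is symmetric. Put $Q(\omega)=L(y(\omega,\omega))$. Cross terms cancel in characteristic 2, so
$$Q\Big(\sum_r\lambda_r\omega_r\Big)=\sum_r\lambda_r^2\,Q(\omega_r).\tag{6}$$

We now compute $Q$ on a product stress. Let $w\in W$ and $q_v=w_vp_v$. Every $2k$-set $S$ has exactly one splitting with $\operatorname{alt}=1$. Therefore (5) gives
$$Q(\hat w)=\sum_vq_{v1}\Big[e_1q_v\sum_{|S|=2k}q_S\Big]=\sum_{j=2}^m\Big(\sum_vq_{v1}q_{vj}\Big)\Big[e_1e_j\sum_{|S|=2k}q_S\Big].$$
Here sets $S$ containing $v$ may be included because they contribute zero. Apply Lemma 8 with $J=[m]\setminus\{1,j\}$. Singleton blocks contribute zero because $\sum_vq_v=0$. We obtain
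$$Q(\hat w)=P_{k+1}(w).\tag{7}$$

**Proposition 9.** *For the generic configuration, $Q(\omega)=0$ implies $\omega=0$.*

*Proof.* By Lemma 7, write $\omega=\sum_r\lambda_r\hat w^{(r)}$. Equations (6), (7) and (3) give, for every $\sigma$,
$$\pi_\sigma Q(\omega)=\sum_r\big(\lambda_r\hat w^{(r)}(\sigma)\big)^2=\omega(\sigma)^2.\qquad∎$$

Let $\mathcal S(K)$ be the space of $(k+1)$-stresses of the generic configuration in $F^{2k+2}$ that are supported on faces of $K$.

**Theorem 10.** *If $f$ is a $\mathbb Z_2$-embedding of $K$ in a $2k$-manifold, then $\dim\mathcal S(K)\le\binom{2k+1}{k}b$.*

*Proof.* Let $N\subseteq Z_k$ be the radical of $\Omega_f$, so that $\dim Z_k/N=b$. Consider the linear map
$$\mathcal S(K)\to(Z_k/N)^{\binom{2k+1}{k}},\qquad\omega\mapsto\big(a_I(\omega)\big)_{I\ni1}.$$
If $\omega$ is in its kernel, then (4) gives $\Omega_f(y(\omega,\omega))=0$. Proposition 6(b) gives $Q(\omega)=0$, and Proposition 9 gives $\omega=0$. So the map is injective. ∎

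*Proof of Theorem 1.* Consider the $f_k$-dimensional space of functions supported on the $k$-faces of $K$. Condition (2) imposes $k+2$ linear equations for each $(k-1)$-face of $K$, and none for other $\rho$. Hence
$$\dim\mathcal S(K)\ge f_k-(k+2)f_{k-1}.$$
For $n\ge2k+2$, the space of all stresses has dimension $\binom{n-k-2}{k+1}$ by Lemma 7. Being supported on $K$ imposes $\binom n{k+1}-f_k$ equations. Hence
$$\dim\mathcal S(K)\ge\binom{n-k-2}{k+1}-\binom n{k+1}+f_k.$$
Both inequalities now follow from Theorem 10. ∎

## 5. Proof of Theorem 2

Number the vertices so that the color classes satisfy $V_1<\dots<V_{k+1}$. Keep the field $F$ of the generic configuration, but use the vectors
$$p_v=p_{v,2c-1}e_{2c-1}+p_{v,2c}e_{2c}\qquad(v\in V_c),$$
whose other coordinates are zero. Then $W=\bigoplus_cW_c$, where $W_c$ is the space of dependencies supported on $V_c$.

A *transversal* is a set with one vertex of each color. A *balanced stress* is an element of $W_1\otimes\dots\otimes W_{k+1}$, viewed as a function on transversals and extended by zero. Equivalently, it is a function supported on transversals such that
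$$\sum_{v\in V_c}\omega(\rho\cup v)p_v=0\tag{8}$$
for every $c$ and every $\rho$ with one vertex of each color other than $c$. Balanced stresses satisfy (2). They are spanned by the restrictions $\tilde w$ of the product stresses $\hat w$ to transversals.

We claim that $Q(\tilde w)=Q(\hat w)$. A term (5) with $\sigma\cup\tau=S\sqcup\{v\}$ can be nonzero only if $v\in V_1$. In that case $e_1p_v$ is a multiple of $e_1e_2$, so $S$ must consist of two vertices of each other color. By our ordering, the alternating splitting of $S$ makes both $\sigma$ and $\tau$ transversals. This proves the claim.

Equations (6) and (7) hold for arbitrary vectors. Equation (3) still holds when $\sigma$ is a transversal, because its monomial involves only coordinates that we kept. As in Proposition 9, we get $\pi_\sigma Q(\omega)=\omega(\sigma)^2$ for every balanced stress $\omega$ and every transversal $\sigma$. So $Q(\omega)=0$ forces $\omega=0$.

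For a balanced stress, $a_I(\omega)=0$ unless $I$ contains one element of each pair $\{2c-1,2c\}$. Exactly $2^k$ such sets contain 1. The proof of Theorem 10 therefore shows that the balanced stresses supported on $K$ form a space of dimension at most $2^kb$.

By (8), this dimension is at least $f_k-2f_{k-1}$. For the complete join it equals $\prod_c\dim W_c=\prod_c(n_c-2)$. ∎

**Balanced shifting.** Take the Stanley–Reisner ring of $K$ modulo two generic linear forms in the variables of each color. By (8), its part of multidegree $(1,\dots,1)$ is dual to the space of balanced stresses supported on $K$. This part therefore vanishes if $K$ embeds in $S^{2k}$. It also vanishes in characteristic zero, since a minor that is a nonzero polynomial modulo 2 is nonzero over $\mathbb Z$.

For an order that starts with the first two vertices of each color, every $k$-face of the balanced shifting must then contain one of these vertices. So the shifted complex does not contain $[3]^{*(k+1)}$. This is [KNN, Conjecture 8.2].

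## 6. Proof of Theorem 3

We need a standard Borsuk–Ulam argument.

**Lemma 11.** *If $f:K\to S^{d-1}$ is an almost embedding, then $\operatorname{alt}$ vanishes on every invariant cycle of degree $d+1$ in $E(K)$.*

*Proof.* The complex $E(K)$ is the augmented chain complex of the deleted join of $K$, graded by dimension plus one. Let $Y$ be the augmented singular complex of $S^{d-1}$, graded in the same way, with the antipodal involution. Normalizing
$$(1-t)x\oplus tx'\longmapsto(1-t)f(x)-tf(x')\in\mathbb R^d\setminus0$$
gives an equivariant map from the deleted join to $S^{d-1}$. Ordering the vertices of each simplex as in $[n]$, we get an equivariant chain map $E(K)\to Y$.

We construct a Smith cochain $\psi$ on $Y$, starting with value 1 on the empty simplex. Suppose $\psi$ is defined through degree $j$. Then $\psi\partial$ is invariant on $Y_{j+1}$, since $\psi(1+T)\partial=\psi\partial\partial=0$. (For $j=0$, use that $1+T=0$ on $Y_0$.) Since $T$ acts freely on singular simplices, we can define $\psi$ on $Y_{j+1}$ so that $\psi(1+T)=\psi\partial$.

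The invariant singular chains of $S^{d-1}$ form the singular complex of $\mathbb{RP}^{d-1}$, which has no homology in dimension $d$. So an invariant cycle in $Y_{d+1}$ equals $\partial c$ with $c$ invariant, and $\psi(\partial c)=\psi(c+Tc)=0$. By Lemma 4, the pullback of $\psi$ agrees with $\operatorname{alt}$ on invariant cycles. ∎

The surjectivity in Theorem 3 amounts to the nonvanishing of some minor, which is an integer polynomial in the coefficients of the linear forms. It therefore suffices to use the generic configuration in $F^{d+1}$, with
$$\theta_i=\sum_vp_{vi}x_v,\qquad\ell=\theta_{d+1},\qquad A=F[K]/(\theta_1,\dots,\theta_d).$$

For $t\le d$, the space $A_t$ is spanned by squarefree monomials $x_\sigma$. Indeed, suppose a monomial of degree $t$ is divisible by $x_u^2$. The relations $\theta_i$ express $x_u$ through variables outside the support of that monomial. Substituting for one factor $x_u$ enlarges the support, and we repeat.

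### Step 1: $A_t=\ell A_{t-1}$ for $t>\lfloor d/2\rfloor$

Put $k=\lfloor d/2\rfloor$. It suffices to show that $(A/\ell A)_{k+1}=0$.

Suppose $d=2k+1$. A functional $\eta$ on this space satisfies $\sum_v\eta(x_\rho x_v)p_v=0$ for $|\rho|=k$. So $\sigma\mapsto\eta(x_\sigma)$ is a stress supported on the $k$-skeleton of $K$. It vanishes by Theorem 10 with $b=0$. Hence $\eta=0$.

Suppose $d=2k$. Coning the map from the origin gives an almost embedding of the cone over $K$ in $\mathbb R^{2k}\subset S^{2k}$. By the previous case, the face ring of the cone modulo $2k+2$ generic forms vanishes in degree $k+1$. Use one form to eliminate the apex variable. Then the face ring of $K$ modulo some $2k+1$ forms, over a field of characteristic 2, vanishes in degree $k+1$. The same therefore holds for generic forms.

### Step 2: higher powers of $\ell$

Put
$$s=d-j,\qquad r=d-2j,\qquad h=\lfloor r/2\rfloor,\qquad t=s-h=\lceil d/2\rceil.$$
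Step 1 settles the case $r=1$, so assume $r\ge2$.

Consider functionals $\eta$ on homogeneous parts of $F[x]/(\theta_1,\dots,\theta_d)$. Each is a linear combination of evaluations $\operatorname{ev}_w$ at common zeros $w\in F^n$ of $\theta_1,\dots,\theta_d$. Write $\ell\eta$ for the functional $g\mapsto\eta(\ell g)$, which has degree one less.

Define chains in the complex $E$ of the full simplex on $[n]$ by
$$\langle\eta,\eta'\rangle=\sum\eta(x_\alpha)\eta'(x_\beta)\,[p_\alpha p_\beta]\,(\alpha,\beta),$$
$$\{\eta,\eta'\}=\sum\eta(x_\alpha)\eta'(x_\beta)\,[e_{d+1}p_\alpha p_\beta]\,(\alpha,\beta).$$
The sums run over disjoint $\alpha,\beta$ with $|\alpha|=\deg\eta$ and $|\beta|=\deg\eta'$. These degrees add to $d+1$ in the first formula and to $d$ in the second.

We have $p_v^2=0$ and $\sum_v\eta(x_\rho x_v)p_v=(\ell\eta)(x_\rho)\,e_{d+1}$. It follows, for $\eta,\eta'$ of positive degree, that
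$$\partial\langle\eta,\eta'\rangle=\{\ell\eta,\eta'\}+\{\eta,\ell\eta'\}.$$
For $\eta,\eta'$ of degree $s$, define
$$z(\eta,\eta')=\sum_{i=0}^{r-1}\langle\ell^i\eta,\ell^{r-1-i}\eta'\rangle.$$
Then $Tz(\eta,\eta')=z(\eta',\eta)$, and the boundary telescopes:
$$\partial z(\eta,\eta')=\{\ell^r\eta,\eta'\}+\{\eta,\ell^r\eta'\}.\tag{9}$$
In every pair occurring in (9), the two sizes differ by $r\ge2$. So $\operatorname{alt}$ vanishes on (9). By Lemma 5, the bilinear form $\operatorname{alt}z(\eta,\eta')$ is symmetric.

Exactly one summand of $z$ has $|\alpha|-|\beta|\in\{0,1\}$, and only this summand contributes to $\operatorname{alt}$. With $q_v=w_vp_v$, we get
$$\operatorname{alt}z(\operatorname{ev}_w,\operatorname{ev}_w)=\ell(w)^{r-1}\sum_{|S|=d+1}[q_S]=\ell(w)^{2h}P_t(w).$$
The last equality is Lemma 8. The only singleton block that can contribute is $\{d+1\}$. Its value is $\ell(w)$, and by parity it occurs exactly when $d$ is even.

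Expand $\eta$ as a combination of evaluations. Cross terms cancel by symmetry, so (3) gives
$$\pi_\sigma\big(\operatorname{alt}z(\eta,\eta)\big)=\eta(\ell^hx_\sigma)^2\qquad(|\sigma|=t).\tag{10}$$

Now let $\eta$ be a functional on $A_s$ that kills $\ell^rA_j$. Then $z(\eta,\eta)$ lies in $E(K)$, and by (9) it is an invariant cycle. Lemma 11 and (10) show that $\eta$ kills $\ell^hA_t$. By Step 1, $\ell^hA_t=A_s$. Hence $\eta=0$, which proves surjectivity.

### Step 3: shifting

The Kalai–Sarkaria conjecture, in the form given in [N, Conjecture 5.1.1], says that if $K$ embeds in $S^{d-1}$, then its shifting contains none of the sets
$$T_{d-j}=\{j+2,\dots,d-j\}\cup\{d-j+2,\dots,d+2\},\qquad0\le j\le\lfloor d/2\rfloor.$$

Recall the definition of symmetric shifting [Ka]. Take generic linear forms $y_1,\dots,y_n$. In each degree $s$ of the face ring, choose a monomial basis greedily in lexicographic order, starting from $y_1^s$. The faces of size $s$ of the shifted complex are the sets $\{i_1-s+1,\,i_2-s+2,\dots,i_s\}$ for which $y_{i_1}\cdots y_{i_s}$ is chosen and $s\le i_1\le\dots\le i_s$. We may assume $n\ge d+2$, since every $T_{d-j}$ contains $d+2$.

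For $j<d/2$, the set $T_{d-j}$ corresponds to $y_{d+1}^{d-2j-1}y_{d+2}^{j+1}$. This monomial is preceded by all monomials of its degree that are divisible by one of $y_1,\dots,y_d,y_{d+1}^{d-2j}$. These span that degree by the surjectivity just proved, so the monomial is not chosen.

For $j=d/2$, the corresponding monomial is $y_{d+2}^{j+1}$. It is preceded by all multiples of $y_1,\dots,y_{d+1}$ of its degree, and these span by Step 1. So it is not chosen either. ∎
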